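\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\AAA{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\oV{\overline{V}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Birationality and small log discrepancies]{Effective birationality and divisors of small log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a nef and big Weil divisor on a projective log canonical variety $X$, with $D-K_X$ pseudo-effective. Suppose that rounding up the order of $D$ along any divisor $E$ over $X$ costs at most $C$ times the log discrepancy of $E$. We prove that $|mD|$ is birational for some $m$ depending only on $\dim(X)$ and $C$. No lower bound on log discrepancies is assumed. The version for pairs contains, for nef divisors, the effective birationality theorems of Hacon--M\textsuperscript{c}Kernan--Xu, Birkar--Zhang, and Birkar. We give applications to big adjoint divisors with arbitrary klt boundary and to minimal log discrepancies of cones.
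\end{abstract}

\maketitle

\section{Introduction}

Shokurov \cite{Sho} showed that termination of flips follows from two properties of minimal log discrepancies: lower semicontinuity and the ascending chain condition (ACC). A proof of the first is given in \cite{Lan}, while the second is open. On a fixed germ, Musta\c{t}\u{a} and Nakamura \cite{MN} reduced ACC to the assertion that divisors of bounded discrepancy suffice to compute minimal log discrepancies; see \cite{Kaw} for smooth threefolds. When the germ varies there is a further difficulty. The exceptional divisors that one has to study are Fano varieties whose own log discrepancies can be arbitrarily small, so the boundedness theorems for $\epsilon$-log canonical varieties do not apply to them.

The difficulty is already visible for the cone over a Fano variety $F$ polarized by a Weil divisor $L$, with $-K_F\equiv aL$. The divisor given by the grading has log discrepancy $a$. Suppose that $a<1$ and that all other log discrepancies of the cone are at least $1$. The ACC conjecture predicts that $a$ is not too close to $1$, that is, the ample divisor $D=K_F+L$ is not too small. The hypothesis gives no uniform lower bound for the log discrepancies of $F$. It does imply that if a divisor $E$ over $F$ has small log discrepancy, then $\ord_E(D)$ is an integer or lies just below one. In this paper we show that a one-sided condition of this kind can replace the $\epsilon$-log canonical hypothesis, on any variety.

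We work over $\CC$. The log discrepancy of a divisor $E$ over $X$ with respect to a pair $(X,\Delta)$ is denoted by $a_E(X,\Delta)$. If $D$ is an $\RR$-Cartier $\RR$-divisor, then $\ord_E(D)$ is the coefficient of $E$ in the pull-back of $D$, and $\{D\}=D-\lfloor D\rfloor$. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $n$ and $C$ be positive integers and let $I\subseteq[0,1]$ be a set satisfying the descending chain condition ${\rm (}$DCC${\rm )}$. There is an integer $m$, depending only on $n$, $C$, and $I$, with the following property. Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ and let $D$ be a nef and big $\RR$-Cartier $\RR$-divisor on $X$ such that
\begin{enumerate}
\item[i)] $D-(K_X+\Delta)$ is pseudo-effective,
\item[ii)] the nonzero coefficients of $\{D\}$ lie in $I$ and $\{D\}\leq C\Delta$, and
\item[iii)] for every exceptional divisor $E$ over $X$, we have
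$$\lceil\ord_E(D)\rceil-\ord_E(D)\leq C\cdot a_E(X,\Delta).$$
\end{enumerate}
Then $|\lfloor kD\rfloor|$ defines a birational map for every $k\geq m$. In particular, $\vol(D)\geq m^{-n}$.
\end{theorem}

The coefficients of $\Delta$ are arbitrary real numbers, and ii) is vacuous for integral $D$. Effective birationality goes back to the work on canonical divisors of Hacon--M\textsuperscript{c}Kernan, Takayama, and Tsuji \cite{HM,Tak,Tsu}. For nef divisors, its three main extensions are special cases of Theorem~\ref{thm_main}.
\begin{itemize}
\item If $D=K_X+\Delta$ and $\Delta$ has coefficients in $I$, then $\ord_E(D)\equiv-a_E(X,\Delta)$ modulo $\ZZ$, so iii) holds with $C=1$. This is the setting of Hacon--M\textsuperscript{c}Kernan--Xu \cite{HMX2}.
\item The same computation applies to $D=p(K_X+\Delta+M)$, for a $\QQ$-factorial generalized log canonical pair whose nef part has Cartier index $p$. This is the setting of Birkar--Zhang \cite{BZ}.
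\item If $X$ is $\epsilon$-log canonical and $D$ is integral, then iii) holds with $C=\lceil1/\epsilon\rceil$. This is the setting of Birkar \cite{Bir2}.
\end{itemize}
Our proof uses \cite{Bir1} and \cite{Bir2}, so it does not give new proofs of these results. The direction of the rounding in iii) is essential. On any klt Fano variety, $D=-K_X$ satisfies $\ord_E(D)-\lfloor\ord_E(D)\rfloor\leq a_E(X)$, but the anticanonical volume $(p+q+r)^2/pqr$ of a well-formed plane $\PP(p,q,r)$ can be arbitrarily small.

Condition iii) holds automatically on the minimal model of an adjoint divisor of bounded index, although the index itself need not stay bounded on that model. This gives a statement in which $D$ need not be nef and nothing is assumed about the coefficients of the boundary.

\begin{corollary}\label{cor_adjoint}
Given positive integers $n$ and $p$, there is $m$ with the following property. If $(X,\Delta)$ is a projective klt pair of dimension $n$ and $D$ is a big $\QQ$-divisor such that $pD$ is Cartier and $D-(K_X+\Delta)$ is nef, then $|kpD|$ defines a birational map for every $k\geq m$.
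\end{corollary}

The core of the paper is a gap theorem on Fano varieties with arbitrary klt singularities.

\begin{theorem}\label{thm_gap}
Given $n$, $C$, and $I$ as above, there is $\eta_0>0$ with the following property. Let $F$ be a klt Fano variety of dimension $n$. Let $D_0,S_1,\ldots,S_r$ be $\QQ$-Cartier integral divisors on $F$ such that the $S_j$ are effective and $S=\sum_jS_j$ is reduced. Let $D=D_0+\sum_jc_jS_j$, with $c_j\in I$, and assume that
$$D\equiv-\eta K_F\quad\text{and}\quad S\equiv-\sigma K_F,\qquad\text{with }\eta>0\text{ and }\sigma\leq C.$$
Suppose that on some log resolution $\pi\colon Y\to F$ of $(F,S)$ there is a big $\RR$-divisor $D_Y$, with $\pi_*D_Y=D$, whose coefficient along each exceptional divisor $E$ is an integer not exceeding $\ord_E(D)+C\cdot a_E(F)$. Then $\eta\geq\eta_0$.
\end{theorem}

To prove this we take a sequence of examples with $\eta\to0$. Following Birkar's method in \cite[\S4]{Bir1}, we restrict to log canonical centers that are birationally bounded. Their prime divisors may have unbounded discrepancy over the bounded models. In the spirit of \cite{MN}, we show that in the limit the condition imposed by such a divisor follows from those imposed by finitely many fixed monomial valuations. This step adapts the use of Diophantine approximation in the study of Chv\'atal--Gomory closures of convex sets \cite{DDV}. Boundedness of complements is what allows us to work with monomial valuations. An averaging argument then contradicts the bigness of $D_Y$.

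For minimal log discrepancies we obtain the following. A \emph{cone} is a variety $X=\Spec\bigoplus_{k\geq0}H^0(F,\cO_F(\lfloor kL\rfloor))$, where $L$ is an ample $\QQ$-divisor on a normal projective variety $F$.

\begin{corollary}\label{cor_cone}
Given $n\geq2$, a rational number $q>0$, and a DCC set $I\subseteq[0,1]$, there is $\delta>0$ with the following property. Let $X$ be an $n$-dimensional cone with vertex $x$, and let $(X,B_X)$ be a klt pair such that $B_X$ is invariant under scaling and has coefficients in $I$. If the divisor $E_0$ given by the grading is the only divisor with center $x$ and log discrepancy less than $q$, then $a_{E_0}(X,B_X)\leq q-\delta$.
\end{corollary}

For $q=1$ and $B_X=0$ this is a case of the $1$-gap conjecture, which is known for toric varieties \cite{Bor} and in dimension three \cite{Jia}; for its role in termination, see \cite{HL}. We do not prove the ACC conjecture, or the $1$-gap conjecture for arbitrary germs: the grading is needed to verify condition iii).

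The paper is organized as follows. In \S2 we collect the results that we use and prove a lemma on subadjunction. In \S3 we give some estimates for monomial valuations. The proof of Theorem~\ref{thm_gap} occupies \S4 and \S5. We deduce Theorem~\ref{thm_main} and Corollary~\ref{cor_adjoint} in \S6, and Corollary~\ref{cor_cone} in \S7.

\section{Birationality and subadjunction: notation and basic facts}

We use the terminology of \cite{KM} and the minimal model program of \cite{BCHM}. We write $G\preceq G'$ if $G'-G$ is pseudo-effective. A \emph{divisorial valuation} is a valuation $w=k\cdot\ord_E$, with $k$ a positive integer. Its log discrepancy is $k$ times that of $E$.

A big $\QQ$-Cartier $\QQ$-divisor $G$ on a normal projective variety $X$ is \emph{potentially birational} if the following holds for general $x,y\in X$, after possibly exchanging them: there is an effective $\Delta\sim_{\QQ}\lambda G$, with $\lambda<1$, such that $(X,\Delta)$ is not klt at $y$, is log canonical at $x$, and has $\{x\}$ as a log canonical center. This property is preserved by adding a big $\QQ$-Cartier $\QQ$-divisor.

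\begin{proposition}[{\cite[Lemmas 2.3.4 and 3.2]{HMX1}}]\label{prop_HMX}
Let $X$ be a normal projective variety of dimension $n$ and let $G$ be a $\QQ$-Cartier integral divisor on $X$.
\begin{enumerate}
\item[i)] If $G$ is potentially birational, then $|K_X+G|$ is birational.
\item[ii)] If $|G|$ is birational, then $(2n+1)G$ is potentially birational. In particular, $K_X+(2n+1)G$ is big.
\item[iii)] If $G$ is Cartier, $|G|$ is free and birational, $H=2(2n+1)G$, and $\Sigma$ is a reduced divisor, then $\Sigma\cdot H^{n-1}\leq2^n\vol(K_X+\Sigma+H)$.
\end{enumerate}
\end{proposition}

\begin{theorem}[{\cite[Theorem 1.7]{Bir1}}]\label{thm_compl}
For every $n$ there is a positive integer $N$ such that every $n$-dimensional klt Fano variety $F$ has an effective $\QQ$-divisor $B$ with $(F,B)$ log canonical and $N(K_F+B)\sim0$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 4.2]{Bir2}}]\label{thm_Birkar}
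Given $n$ and $\epsilon>0$, there is $m_0$ with the following property. Let $X$ be a projective $\epsilon$-log canonical variety of dimension $n$ and let $G$ be a nef and big $\RR$-divisor with $K_X\preceq G$. Suppose that $G$ is the sum of a pseudo-effective integral divisor and an effective $\RR$-divisor whose nonzero coefficients are at least $1$. Then $|\lfloor m_0G\rfloor|$ is birational.
\end{theorem}

We next recall subadjunction. Let $F$ be a klt variety and $\Delta$ an effective $\QQ$-Cartier $\QQ$-divisor. A subvariety $V$ is an \emph{exceptional center} of $(F,\Delta)$ if, near the generic point of $V$, the pair is log canonical with a unique log canonical place $E$, and $E$ has center $V$. Let $\nu\colon\oV\to V$ be the normalization. Realize $E$ on a log resolution, let $g\colon E\to\oV$ be the induced map, and define $\Delta_E$ by adjunction, so that $K_E+\Delta_E$ is the pull-back of $K_F+\Delta$. For a prime divisor $Q$ on $\oV$, let $t_Q$ be the largest $t$ such that $(E,\Delta_E+t\,g^*Q)$ is sub-log canonical over the generic point of $Q$.

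By Kawamata's theorem, in the form given in \cite[Theorem 8.6.1]{Kol}, the divisor $\Theta=\sum_Q(1-t_Q)Q$ is effective. This assertion is local on $F$. If $F$ is projective, then moreover
\begin{equation}\label{eq_subadj}
(K_F+\Delta)|_{\oV}\sim_{\QQ}K_{\oV}+\Theta+J,
\end{equation}
where $J$ is the push-forward of a nef $\QQ$-divisor from a birational model of $\oV$. We need two sharper bounds for $t_Q$. They are variants of those in \cite[\S4]{HMX2} and \cite[\S3]{Bir1}.

\begin{lemma}\label{lem_subadj}
Suppose that $V$ meets the smooth locus of $F$, and let $z$ be the generic point of $\nu(Q)$.
\begin{enumerate}
\item[i)] Let $G_1,\ldots,G_k$ be $\QQ$-Cartier integral divisors whose supports do not contain $V$. If $e$ is the least common denominator of the numbers $\ord_Q(G_j|_{\oV})$, then $t_Q\leq1/e$.
\item[ii)] Let $G$ be an effective Cartier divisor not containing $V$. If $c>0$ and $(F,cG)$ is not klt at $z$, then $t_Q\leq c\cdot\ord_Q(G|_{\oV})$.
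\end{enumerate}
\end{lemma}

\begin{proof}
By taking cyclic covers we get a finite morphism $h$ from a normal variety $F'$ onto a neighborhood of $z$, \'etale over the smooth locus, such that every $h^*G_j$ is Cartier. A component $V'$ of $h^{-1}(V)$ dominating $V$ is an exceptional center of $(F',h^*\Delta)$. Its log canonical place maps to $E$ by a generically finite crepant map. Let $Q'$ be a prime divisor over $Q$ on the normalization of $V'$, with ramification index $e'$. Sub-log canonicity is preserved by crepant pull-back, hence $e't_Q\leq t_{Q'}\leq1$. Since $e$ divides $e'$, we obtain i).

For ii), let $f$ be a log resolution of $(F,\Delta+cG)$ on which $E$ appears. Let $E'$ be the union of the divisors other than $E$ with coefficient at least $1$ in the crepant boundary. Suppose that the inequality fails. Then $(E,\Delta_E+cG|_E)$ is sub-klt over the generic point of $Q$, so the fiber of $g$ over this point does not meet $E'$. This fiber is open and closed in $E\cap f^{-1}(z)$. By the connectedness theorem \cite[Theorem 5.48]{KM}, the set $(E\cup E')\cap f^{-1}(z)$ is connected, hence $E'$ does not meet $f^{-1}(z)$. However, $(F,cG)$ has a non-klt place on this resolution whose center contains $z$. It is different from $E$, because $G$ does not contain $V$. This is a contradiction.
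\end{proof}

\section{Monomial valuations: estimates and approximation}

Let $W$ be a smooth projective variety of dimension $d\geq1$. Let $\Sigma=E_1+\cdots+E_s$ be a simple normal crossing divisor such that every nonempty intersection of its components is irreducible. Let $H$ be a very ample divisor such that each $|H-E_j|$ is free. We put $\deg(R)=R\cdot H^{d-1}$.

Denote by $\cC\subseteq\RR^s_{\geq0}$ the set of those $b$ for which $\bigcap_{b_j>0}E_j$ is nonempty. It is a union of coordinate cones. We write $|b|=\sum_j|b_j|$. Each $b\in\cC$ determines a monomial valuation $v_b$ with $v_b(E_j)=b_j$, which is divisorial if $b$ is integral and nonzero. For a divisorial valuation $w$ we put
$$b(w)=\big(w(E_1),\ldots,w(E_s)\big)\in\cC\cap\ZZ^s,$$
and we write $b(Q)$ for $b(\ord_Q)$.

\begin{lemma}\label{lem_monomial}
Let $R$ be an effective $\RR$-divisor on $W$.
\begin{enumerate}
\item[i)] The function $b\mapsto v_b(R)$ is homogeneous, and concave on each cone of $\cC$. Moreover, $|v_b(R)-v_{b'}(R)|\leq\deg(R)\cdot|b-b'|$ for all $b,b'\in\cC$.
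\item[ii)] For every divisorial valuation $w$, we have
$$0\leq w(R)-v_{b(w)}(R)\leq\deg(R)\cdot a_w(W,\Sigma).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Homogeneity, concavity, and the first inequality in ii) follow from the definition of $v_b$. For the rest we may assume that $R$ is prime, of degree $\rho$.

Let $x$ be a closed point, lying on exactly $E_1,\ldots,E_k$, say. By the assumption on $H$, there are sections $s_0,\ldots,s_d$ of $H$ such that the $z_j=s_j/s_0$ are local coordinates at $x$, with $z_j$ defining $E_j$ for $j\leq k$. If $x\in R$, then the closure of the image of $R$ under $(z_1,\ldots,z_d)$ is a hypersurface of degree at most $\rho$. Thus a local equation $f$ of $R$ at $x$ always satisfies $fg=h(z)$, where $g\in\cO_{W,x}$ and $h$ is a nonzero polynomial of degree at most $\rho$.

Suppose that $b\leq b'$ coordinatewise, and take $x$ in the center of $v_{b'}$. Since $v_{b'}(g)\geq v_b(g)$, we have
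$$0\leq v_{b'}(f)-v_b(f)\leq v_{b'}(h)-v_b(h)\leq\rho|b'-b|.$$
The general case of i) follows by comparing $b$ and $b'$ with their coordinatewise minimum.

For ii), put $b=b(w)$ and take $x$ general in the center of $w$. Since $w(g)\geq v_b(g)$, it suffices to bound $w(h)-v_b(h)$. The map $z$ is \'etale at $x$, so we may work on $\AAA^d$, with boundary $z_1\cdots z_k=0$. If $b=0$, we use that $h$ has multiplicity at most $\rho$ everywhere, hence log canonical threshold at least $1/\rho$.

If $b\neq0$, choose a basis $y_1,\ldots,y_k$ for the Laurent monomials in $z_1,\ldots,z_k$, with $w(y_1)>0$ and $w(y_j)=0$ for $j>1$. Then $w$ has a center on the toric chart $\AAA^1\times(\CC^*)^{k-1}\times\AAA^{d-k}$, contained in the divisor $E$ defined by $y_1$. Write $h=y_1^e\widetilde h$, with $\widetilde h|_E\neq0$. The product $y_1^e\cdot\widetilde h|_E$ is the initial form of $h$ with respect to $b$, a polynomial in $z$ of degree at most $\rho$. Therefore $\widetilde h|_E$ has multiplicity at most $\rho$ at every point. By inversion of adjunction, the chart with boundary $E+\frac1\rho\dv(\widetilde h)$ is log canonical near $E$. Hence $w(h)-v_b(h)=w(\widetilde h)\leq\rho\cdot a_w(W,\Sigma)$.
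\end{proof}

We also need a standard consequence of Kronecker's theorem.

\begin{lemma}\label{lem_Kronecker}
For every nonzero $\zeta\in\RR^k$ and every $\delta>0$, we can write $\zeta$ as a positive linear combination of finitely many vectors in $\ZZ^k$, each at distance less than $\delta$ from the ray $\RR_{>0}\zeta$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the smallest rational subspace containing $\zeta$. By Kronecker's theorem, $\{t\zeta\mid t\geq1\}$ has dense image in $\Lambda/(\Lambda\cap\ZZ^k)$. Choose a simplex in $\Lambda$ that contains $0$ in its interior and whose vertices have norm less than $\delta$. After slightly moving the vertices $y_j$, we may assume that $t_j\zeta+y_j$ is integral for some $t_j\geq1$. If $\sum_j\alpha_jy_j=0$ with $\alpha_j>0$, then $\sum_j\alpha_j(t_j\zeta+y_j)$ is a positive multiple of $\zeta$.
\end{proof}

\section{Fano varieties: passing to a bounded model}

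In this section and the next we assume that Theorem~\ref{thm_gap} fails. Thus we have a sequence of examples, indexed by $i$, with $\eta_i\to0$. We pass to subsequences freely and usually omit the index. A quantity is \emph{bounded} if it is bounded independently of $i$.

Let $B$ and $N$ be as in Theorem~\ref{thm_compl}. Let $m$ be the least positive integer such that $|-mK_F|$ is birational, and fix $P\in|-mK_F|$. By Proposition~\ref{prop_HMX} and the minimality of $m$, the divisor $P$ is not potentially birational. Put $\tau=\eta/m$. Numerical and $\RR$-linear equivalence agree on a klt Fano variety, hence
\begin{equation}\label{eq_tau}
D\sim_{\RR}\tau P,\qquad\text{with}\quad\tau\to0.
\end{equation}
Since $D_Y$ is big, we can also fix an effective very ample divisor $A_0$ on $Y$, a number $\epsilon_0>0$, and an $\RR$-linear combination $\varphi_0$ of principal divisors such that
\begin{equation}\label{eq_phi0}
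D_Y+\varphi_0\geq\epsilon_0A_0.
\end{equation}

\begin{proposition}\label{prop_center}
After passing to a subsequence, there are subvarieties $V\subseteq F$ of a fixed dimension $d\geq1$, passing through very general points, such that $P^d\cdot V$ is bounded and one of the following holds:
\begin{enumerate}
\item[i)] $V=F$. In this case we put $\lambda=0$, $J=0$, and $t_Q=1$ for all $Q$.
\item[ii)] $V$ is an exceptional center of $(F,\Delta)$, where $\Delta\sim_{\QQ}\lambda P$ and $\lambda\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $P^n\to\infty$. Fix very general points $x,y\in F$. Call $d$ \emph{admissible} if, along a subsequence, there are effective divisors $\Delta\sim_{\QQ}\lambda P$ with $\lambda\to0$ and the following property. After possibly exchanging $x$ and $y$, the pair $(F,\Delta)$ is not klt at $y$, it is log canonical near $x$, and it has a unique log canonical place whose center $V$ contains $x$, with $\dim(V)=d$.

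We use the usual procedure for creating and cutting centers, with tie-breaking; see \cite[2.31]{Bir1} and \cite[\S2.3]{HMX1}. Creating a center requires a divisor equivalent to $O\big((P^n)^{-1/n}\big)\cdot P$, so some $d<n$ is admissible. Lowering the dimension of a center $V$ of dimension $d>0$ requires adding a divisor equivalent to $O\big((P^d\cdot V)^{-1/d}\big)\cdot P$. Therefore, if $P^d\cdot V$ is unbounded, a smaller integer is admissible. Finally, $0$ is not admissible, since $P$ is not potentially birational. The least admissible $d$ has the required properties.
\end{proof}

Let $k_0$ be a countable algebraically closed field over which the varieties, prime divisors, and functions chosen before the proposition are defined. Since $V$ contains a very general point, its conjugates over $k_0$ include the very general members of a covering family. They all have the properties in the proposition. Cutting down the base of this family and resolving, we obtain a morphism $Y'\to\cT$ of smooth projective varieties and a generically finite morphism $Y'\to Y$. We may assume that $V$ is the birational image of a very general fiber $U$ of $Y'\to\cT$. If $V=F$, we take $U=Y'=Y$.

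Divisors on $F$ or $Y$ and their pull-backs to $U$ or $\oV$ will be denoted by the same letter. Define $\Gamma'$ by requiring $K_{Y'}+\Gamma'$ to be the crepant pull-back of $K_F$. Put $\Gamma=\Gamma'|_U$, so that $K_U+\Gamma=K_F|_U$. For a divisorial valuation $w$ of the function field of $V$, put
$$a(w)=a_w(U,\Gamma).$$
Being sub-klt or sub-log canonical is preserved by crepant generically finite pull-back and by restriction to a general fiber. Hence $a(w)>0$, and $(U,\Gamma+B)$ is sub-log canonical with $K_U+\Gamma+B\sim_{\QQ}0$.

For a prime divisor $Q$ on $\oV$, let $\gamma_Q=Q\cdot P^{d-1}>0$. Let $e_Q$ be the least common denominator of the orders along $Q$ of $K_F$, $NB$, $P$, $D_0$, and the $S_j$.

\begin{lemma}\label{lem_restrict}
With this notation, the following hold:
\begin{enumerate}
\item[i)] If $a(w)<1$, then $w(D_Y)$ is an integer and $w(D_Y)\leq w(D)+C\cdot a(w)$.
\item[ii)] For every $Q$, we have $t_Q\leq1/e_Q$ and $t_Q\leq a(Q)$.
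\item[iii)] We have $\sum_Q\big(a(Q)-t_Q\big)\gamma_Q\leq\lambda\,(P^d\cdot V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde S$ be the strict transform of $S$ on $Y$. The pair $(Y,\widetilde S+\sum E)$ is log canonical, where $E$ runs over the $\pi$-exceptional divisors. Pulling back and restricting to $U$, we get
$$a(w)\geq w(\widetilde S)+\sum_Ea_E(F)\,w(E).$$
This gives the inequality in i). If $a(w)<1$, it also gives $w(\widetilde S)=0$. Since $\{D_Y\}$ is supported on $\widetilde S$, the number $w(D_Y)$ is then an integer.

Assertions ii) and iii) are trivial if $V=F$. Otherwise, the first inequality in ii) is Lemma~\ref{lem_subadj} i). For the second we may assume that $a(Q)<1$. Then $Q$ corresponds to a component of $Q'|_U$, where $Q'$ is a component of $\Gamma'$ with coefficient $1-a(Q)$. For each of the finitely many such $Q'$, choose an effective Cartier divisor $G$ on $F$ containing its image. As $U$ is general, $G$ does not contain $V$ and $\ord_Q(G)=\ord_{Q'}(G)$. With $c=a(Q)/\ord_Q(G)$, the pair $(F,cG)$ is not klt along the image of $Q'$, which contains $\nu(Q)$. Now apply Lemma~\ref{lem_subadj} ii).

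For iii), compare (\ref{eq_subadj}) with $K_F|_{\oV}=K_{\oV}+\sum_Q(1-a(Q))Q$ and intersect with $P^{d-1}$.
\end{proof}

From now on we replace $U$ by higher smooth models when convenient, keeping the function $a$. Intersection numbers involving $P$ are computed on $U$.

\begin{proposition}\label{prop_model}
For $i\gg0$ there is a triple $(W,\Sigma,H)$ as in \S3, with $W$ birational to $V$, such that the following hold for a constant $c$ independent of $i$:
\begin{enumerate}
\item[i)] The triples $(W,\Sigma,H)$ belong to a bounded family, and $H\preceq cP$.
\item[ii)] Every prime divisor $Q$ on $W$ that is not contained in $\Sigma$ is also a divisor on $\oV$. It satisfies $e_Q=a(Q)=1$, $\ord_Q(B+P+S)=0$, and $\gamma_Q\geq c^{1-d}\deg(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $V$ passes through a general point, $|P|$ restricts to a birational linear system on $V$. We may thus assume that $P\geq A$ on $U$, where $A$ is an effective Cartier divisor such that $|A|$ is free and birational. Let $\psi\colon U\to V_0$ be the morphism defined by $|A|$. The degree of $V_0$ is at most $P^d\cdot V$.

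Let $\Sigma_V$ be the sum of the prime divisors $Q$ on $\oV$ with $e_Q\geq2$ or $\ord_Q(B+P+S)>0$. By Lemma~\ref{lem_restrict} ii), we have $\Sigma_V\leq2\Theta+NB+P+S$. Let $\Sigma_U$ be the sum of its strict transform and of all exceptional divisors of $U\to\oV$. The divisor $K_{\oV}+(2d+1)P+2J$ is big by Proposition~\ref{prop_HMX} ii). Pushing forward to $\oV$ and adding this divisor, we obtain
$$\vol\big(K_U+\Sigma_U+2(2d+1)A\big)\leq\vol\big(2(K_{\oV}+\Theta+J)+NB+S+(6d+4)P\big).$$
By (\ref{eq_subadj}), the right-hand side is at most $(2\lambda+N+C+6d+4)^d(P^d\cdot V)$, which is bounded. By Proposition~\ref{prop_HMX} iii), the degree of $\psi_*\Sigma_U$ is bounded too. Hence the couples $(V_0,\psi_*\Sigma_U)$ lie in a bounded family.

Resolving this family, by Noetherian induction, gives birational morphisms $W\to V_0$ and a bounded family of triples $(W,\Sigma,H)$ as in \S3 with two properties. First, $\Sigma$ contains the exceptional divisors and the inverse image of $\psi_*\Sigma_U$. Second, if $A_W$ is the pull-back of the hyperplane class, then for a fixed $c$ the divisor $cA_W-H$ is linearly equivalent to an effective divisor supported on $\Sigma$. We may assume that $U$ dominates $W$. This gives i).

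A prime divisor $Q\not\subseteq\Sigma$ on $W$ maps onto a divisor in $V_0$, and its transform on $U$ is not in $\Sigma_U$. Thus it is a divisor on $\oV$ with $e_Q=1$ and $\ord_Q(B+P+S)=0$. On this transform we have $H\preceq cA\preceq cP$, and all three divisors are nef. Therefore $\gamma_Q\geq c^{1-d}\deg(Q)$ and $\gamma_Q\geq A^{d-1}\cdot Q\geq1$. Finally, $a(Q)$ is a positive integer because $e_Q=1$. Lemma~\ref{lem_restrict} gives $a(Q)\leq1+\lambda(P^d\cdot V)$, so $a(Q)=1$ for $i\gg0$.
\end{proof}

The push-forwards of $B$, $P$, and $S$ from $U$ to $W$ are supported on $\Sigma$. They have bounded degree, since $P\cdot H^{d-1}\leq c^{d-1}(P^d\cdot V)$. As $P$ and $S$ are nef on $U$, the negativity lemma gives a constant $C_1$ such that for every divisorial valuation $w$,
\begin{equation}\label{eq_PS}
0\leq w(P),\,w(S)\leq C_1|b(w)|.
\end{equation}
The next lemma is where the complement $B$ is used.

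\begin{lemma}\label{lem_disc}
There is a constant $C_2$ such that for every prime divisor $Q$ on $\oV$, every nonzero $b\in\cC\cap\ZZ^s$, and every $t>0$, we have
$$a(v_b)\leq C_2\big(t\cdot a(Q)+|b-t\cdot b(Q)|\big).$$
\end{lemma}

\begin{proof}
The sub-pair $(U,\Gamma+B)$ is crepant to a sub-log canonical sub-pair $(W,B_W)$ with $K_W+B_W\equiv0$. By Proposition~\ref{prop_model}, $B_W$ is supported on $\Sigma$. Its coefficients are at most $1$ and its degree is bounded, so its coefficients are bounded. For every $w$ we have
\begin{equation}\label{eq_a}
a(w)=a_w(W,\Sigma)+w(\Sigma-B_W)+w(B).
\end{equation}
In particular, $a_Q(W,\Sigma)\leq a(Q)$.

The divisor $B$ is semiample on $U$. Choose an effective $B'\sim_{\QQ}B$ on $U$ that contains the center of neither $v_b$ nor $\ord_Q$. Let $B^\flat$ and $R$ be the push-forwards of $B$ and $B'$ to $W$; they have the same bounded degree. Since $B-B'$ is the pull-back of $B^\flat-R$, we have $w(B)=w(B^\flat)-w(R)$ for $w=v_b$ and $w=\ord_Q$. For these two valuations, (\ref{eq_a}) becomes
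$$a(w)=a_w(W,\Sigma)+\langle\alpha,b(w)\rangle-w(R),$$
with $\alpha\in\RR^s$ bounded. The homogeneous function $f(b')=\langle\alpha,b'\rangle-v_{b'}(R)$ has bounded Lipschitz constant by Lemma~\ref{lem_monomial} i). We have $f(b)=a(v_b)$, while Lemma~\ref{lem_monomial} ii) gives $f(b(Q))\leq(1+\deg(R))\,a(Q)$. The assertion follows by comparing $f(b)$ with $f(t\cdot b(Q))$.
\end{proof}

\section{A proof of the gap theorem}

We keep the notation of \S4. By the \emph{test numbers} of an $\RR$-divisor on $W$ we mean its intersection numbers with $H^{d-1}$ and, if $d\geq2$, with the classes $E_k\cdot H^{d-2}$. After passing to a subsequence, we may assume that $s$, the set $\cC$, and the test numbers of the $E_j$ are independent of $i$. For $z\in\RR^s$ we write $z\cdot E=\sum_jz_jE_j$. By the Hodge index theorem, $z\cdot E\equiv0$ if and only if its test numbers vanish. Hence the subspace
$$\cN=\{z\in\RR^s\mid z\cdot E\equiv0\}$$
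is independent of $i$.

By (\ref{eq_tau}), the divisor $D-\tau P$ on $U$ is an $\RR$-linear combination of principal divisors, so it is the pull-back of its push-forward to $W$. By Proposition~\ref{prop_model} ii), this push-forward has integer coefficients outside $\Sigma$. We write it as $\ell\cdot E+T$, with $T$ integral and $\ell\in[0,1)^s$. For a divisorial valuation $w$, put
$$y(w)=w(D)-w(T)=\tau\,w(P)+\langle\ell,b(w)\rangle.$$
We may assume that $\ell_i\to\ell_\infty$. By (\ref{eq_tau}) and (\ref{eq_PS}),
\begin{equation}\label{eq_y}
\text{if }b(w_i)=b\text{ for all }i,\text{ then }y(w_i)\to\langle\ell_\infty,b\rangle.
\end{equation}
The test numbers of $\ell\cdot E\equiv-T$ are integers and converge. Therefore $\ell-\ell_\infty\in\cN$ for $i\gg0$.

We now use the bigness of $D_Y$. Let $\varphi=\varphi_0+\epsilon_0\dv(f)$, where $f\in H^0(Y,\cO_Y(A_0))$ is general. By (\ref{eq_phi0}) we have $D_Y+\varphi\geq0$ on $Y$, and pushing forward gives $D+\varphi\geq0$ on $F$. Restricting the functions involved to $V$, we obtain an $\RR$-linear combination $\varphi_W$ of principal divisors on $W$. Consider
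$$Z=\varphi_W+T+\ell_\infty\cdot E\equiv(\ell_\infty-\ell)\cdot E\equiv0.$$
Write $Z=z\cdot E+R$, where $R$ has no component in $\Sigma$. The coefficient of $R$ along a prime divisor $Q\not\subseteq\Sigma$ is $\ord_Q(D+\varphi)$, so $R$ is effective. Moreover $R\neq0$, since its support contains the divisor cut out by the general member $A_0+\dv(f)$ of $|A_0|$.

From $D+\varphi\geq0$ we get, for every divisorial valuation $w$,
\begin{equation}\label{eq_Z1}
w(Z)\geq\langle\ell_\infty,b(w)\rangle-y(w).
\end{equation}
From $D_Y+\varphi\geq0$ and Lemma~\ref{lem_restrict} i) we get
\begin{equation}\label{eq_Z2}
w(Z)\geq\langle\ell_\infty,b(w)\rangle-\lfloor y(w)+C\cdot a(w)\rfloor\qquad\text{if }a(w)<1.
\end{equation}

For a prime divisor $Q$ on $\oV$ with $b(Q)\neq0$, let $\xi(Q)=b(Q)/|b(Q)|$. We say that $Q$ is \emph{good} if $a(Q)\leq t_Q+\sqrt{\lambda}\,|b(Q)|$.

\begin{proposition}\label{prop_limit}
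Suppose that along a subsequence we have good divisors $Q_i$ with $\xi(Q_i)\to\xi$. Then along a further subsequence one of the following holds:
\begin{enumerate}
\item[i)] $\xi(Q_i)=\xi$ and $\ord_{Q_i}(Z_i)\geq0$.
\item[ii)] $v_\xi(Z_i)\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
After passing to a subsequence, we are in one of three cases.

\noindent{\bf Case 1}. Both $b(Q_i)=b$ and $e_{Q_i}=e$ are constant. The nonnegative integers $k_j=e\cdot\ord_{Q_i}(S_j)$ have bounded sum by (\ref{eq_PS}), and $e\cdot y(Q_i)\in\ZZ+\sum_jk_jc_j$. Since $I$ satisfies DCC and the $y(Q_i)$ are bounded, the $y(Q_i)$ lie in a DCC set. We may therefore assume that they form a nondecreasing sequence. By (\ref{eq_y}), we have $y(Q_i)\leq\langle\ell_\infty,b\rangle$, and (\ref{eq_Z1}) gives i).

\noindent{\bf Case 2}. The vector $b(Q_i)=b$ is constant and $e_{Q_i}\to\infty$. Since $Q_i$ is good, Lemma~\ref{lem_restrict} ii) gives $a(Q_i)\to0$. Thus $y(Q_i)+C\cdot a(Q_i)$ converges to $\langle\ell_\infty,b\rangle$, so its integer part is at most $\langle\ell_\infty,b\rangle$ for $i\gg0$. Now (\ref{eq_Z2}) gives i).

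\noindent{\bf Case 3}. We have $|b(Q_i)|\to\infty$. Since $Q_i$ is good, $a(Q_i)/|b(Q_i)|\to0$. Fix a nonzero $b\in\cC\cap\ZZ^s$ and $t>0$. Applying Lemma~\ref{lem_disc} with $t/|b(Q_i)|$ in place of $t$, we obtain
\begin{equation}\label{eq_limsup}
\limsup_i a(v_b)\leq C_2|b-t\xi|.
\end{equation}
Fix $\delta>0$ with $(1+CC_2)\delta<1$. By Lemma~\ref{lem_Kronecker}, we can write
$$\big(\xi,\langle\ell_\infty,\xi\rangle\big)=\sum_k\alpha_k\,(b^{(k)},n_k),\qquad\alpha_k>0,$$
where each $(b^{(k)},n_k)\in\ZZ^s\times\ZZ$ is nonzero and at distance less than $\delta$ from the ray spanned by the left-hand side. Since $\delta<1$, each $b^{(k)}$ is nonnegative and its support is contained in that of $\xi$. We also have $|n_k-\langle\ell_\infty,b^{(k)}\rangle|<\delta$; in particular, $b^{(k)}\neq0$.

Put $w_k=v_{b^{(k)}}$. By (\ref{eq_y}) and (\ref{eq_limsup}), for $i\gg0$ we have $a(w_k)<1$ and $y(w_k)+C\cdot a(w_k)<n_k+1$. Hence (\ref{eq_Z2}) gives $w_k(Z)\geq\langle\ell_\infty,b^{(k)}\rangle-n_k$. The function $b\mapsto v_b(Z)=\langle z,b\rangle+v_b(R)$ is concave and homogeneous on the smallest cone containing $\xi$, so
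$$v_\xi(Z)\geq\sum_k\alpha_kw_k(Z)\geq\sum_k\alpha_k\big(\langle\ell_\infty,b^{(k)}\rangle-n_k\big)=0.$$
This is ii).
\end{proof}

If $Z$ had nonnegative order along every prime divisor of $\oV$, then $Z\equiv0$ would force $R=0$. We finish by showing that the weaker conclusion of Proposition~\ref{prop_limit} is enough.

\begin{proof}[Proof of Theorem~\ref{thm_gap}]
On the compact set $\{\xi\in\cC\mid|\xi|=1\}$, consider the measure
$$\mu_i=\sum_Q\gamma_Q\,|b(Q)|\,\delta_{\xi(Q)},$$
where $Q$ runs over the finitely many prime divisors on $\oV$ with $b(Q)\neq0$. For every $u\in\RR^s$, the projection formula gives
\begin{equation}\label{eq_moment}
\int\langle u,\xi\rangle\,d\mu_i=(u\cdot E)\cdot P^{d-1}.
\end{equation}
In particular, the total mass is $\Sigma\cdot P^{d-1}\leq sc\,(P^d\cdot V)$, which is bounded. We may assume that $\mu_i$ converges weakly to a measure $\mu$, possibly zero. By Lemma~\ref{lem_restrict}, the divisors that are not good contribute mass at most $\sqrt{\lambda}\,(P^d\cdot V)$, which tends to $0$.

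Let $\cN_0\subseteq\cN$ consist of those $u$ with $\langle u,\xi\rangle=0$ for all $\xi\in\Supp(\mu)$. Let $z'$ be the orthogonal projection of $z$ to $\cN_0^\perp$, and put
$$Z'=z'\cdot E+R\equiv0,\qquad\kappa=\|z'\|+\deg(R)>0,$$
where $\|\cdot\|$ is the Euclidean norm. By Lemma~\ref{lem_monomial}, the function $b\mapsto v_b(Z')$ is $\kappa$-Lipschitz, and for every $Q$ we have
\begin{equation}\label{eq_lower}
\ord_Q(Z')\geq v_{b(Q)}(Z')\geq\langle z',b(Q)\rangle\geq-\kappa|b(Q)|.
\end{equation}

Fix $\delta>0$. We claim that the mass contributed to $\mu_i$ by the divisors with
\begin{equation}\label{eq_bad}
\ord_Q(Z')<-\delta\kappa|b(Q)|
\end{equation}
tends to $0$. If not, then along a subsequence the contribution of the good divisors satisfying (\ref{eq_bad}) converges to a nonzero measure $\mu'\leq\mu$. Take $\xi\in\Supp(\mu')$ and good divisors $Q_i$ satisfying (\ref{eq_bad}) with $\xi(Q_i)\to\xi$. Since $\xi\in\Supp(\mu)$, we have $\langle z-z',\xi\rangle=0$. Hence the conclusion of Proposition~\ref{prop_limit} holds for $Z'$ as well as for $Z$. Alternative i) contradicts (\ref{eq_bad}) at once. Alternative ii) gives
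$$\frac{\ord_{Q_i}(Z')}{|b(Q_i)|}\geq v_{\xi(Q_i)}(Z')\geq-\kappa\,|\xi(Q_i)-\xi|,$$
which contradicts (\ref{eq_bad}) for $i\gg0$. This proves the claim.

The claim, for all $\delta$, together with (\ref{eq_lower}) shows that the negative terms in
$$\sum_Q\gamma_Q\ord_Q(Z')=Z'\cdot P^{d-1}=0$$
have sum $o(\kappa)$. Here $Q$ runs over all prime divisors on $\oV$. Consequently
\begin{equation}\label{eq_positive}
\sum_Q\gamma_Q\max\{\ord_Q(Z'),0\}=o(\kappa).
\end{equation}
By Proposition~\ref{prop_model} ii), the components of $R$ contribute at least $c^{1-d}\deg(R)$ to this sum. Thus $\deg(R)=o(\kappa)$, and we may assume that $z'/\kappa$ converges to a unit vector $u\in\cN_0^\perp$.

The test numbers of $R$ lie between $0$ and $\deg(R)$, because $R$ has no component in $\Sigma$ and each $H-E_k$ is nef. Since $z'\cdot E\equiv-R$, the test numbers of $u\cdot E$ vanish, that is, $u\in\cN$. By (\ref{eq_moment}), we get $\int\langle u,\xi\rangle\,d\mu=0$. On the other hand, (\ref{eq_lower}) and (\ref{eq_positive}) give $\int\max\{\langle u,\xi\rangle,0\}\,d\mu=0$. Hence $\langle u,\xi\rangle=0$ on $\Supp(\mu)$, so $u\in\cN_0$. This is impossible for a unit vector in $\cN_0^\perp$, and the proof is complete.
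\end{proof}

\section{A proof of the birationality theorem}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We first pull back $D$ to a $\QQ$-factorial dlt modification of $(X,\Delta)$. By iii), its coefficients along the extracted divisors are integers. Let $S$ be the reduced divisor with the same support as $\{D\}$. The nonzero elements of $I$ are bounded away from $0$, so after increasing $C$ we have $S\leq C\Delta$. We may therefore assume that $X$ is $\QQ$-factorial and klt, that
\begin{equation}\label{eq_hyp}
K_X\preceq D,\qquad S\preceq C(D-K_X),
\end{equation}
and that for every divisor $E$ over $X$,
\begin{equation}\label{eq_defect}
\lceil\ord_E(D)\rceil-\ord_E(D)\leq C\cdot a_E(X).
\end{equation}
The last inequality is trivial when $E$ is not exceptional.

Let $\eta_0$ be a constant that works in Theorem~\ref{thm_gap} for $2C$, $I$, and all dimensions up to $n$. Choose an integer $t>2/\eta_0$ and put $t'=t+2C(1+t)+1$. Choose $\epsilon\in(0,1/2]$ with $8C\epsilon<\eta_0$ and $4C\epsilon t'\leq1$.

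There are finitely many divisors $E$ over $X$ with $a_E(X)<\epsilon$. Let $q\colon X'\to X$ be a $\QQ$-factorial model extracting exactly these, and write $K_{X'}+\Omega=q^*K_X$. Put $M=q^*D$. Let $D'=M+G$ be obtained from $M$ by rounding up the exceptional coefficients, and let $S'$ be the strict transform of $S$. The coefficients of $\Omega$ are at least $1/2$. Hence (\ref{eq_hyp}) and (\ref{eq_defect}) give
\begin{equation}\label{eq_prime}
0\leq G\leq2C\epsilon\,\Omega,\qquad\Omega\preceq M-K_{X'},\qquad S'\preceq C(M-K_{X'}).
\end{equation}

We claim that $K_{X'}+tM$ is pseudo-effective. Suppose that it is not. Since $M$ is nef and big, $tM$ is $\RR$-linearly equivalent to a klt boundary. We can thus run a $(K_{X'}+tM)$-MMP that ends with a Mori fiber space $X''\to\cT$. We denote push-forwards to $X''$ by double primes. The divisor $M''$ is big, hence ample over $\cT$. It follows that a general fiber $F$ is a klt Fano variety and that $M''|_F\equiv-\beta K_F$, with $0<\beta<1/t$. By (\ref{eq_prime}), we have $S''|_F\equiv-\sigma K_F$ with $\sigma\leq2C$, and $D''|_F\equiv-\eta K_F$ with
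$$0<\eta\leq\beta+2C\epsilon(1+\beta)<\eta_0.$$

Let $Y$ be a common log resolution of these models and divisors. By the negativity lemma, the pull-backs to $Y$ satisfy $M\leq M''$ and $K_{X'}+tM\geq K_{X''}+tM''$. Therefore every prime divisor $E$ on $Y$ satisfies
$$\ord_E(D)\leq\ord_E(D'')\quad\text{and}\quad a_E(X)\leq a_E(X')\leq a_E(X'').$$
Let $D_Y$ be obtained from the pull-back of $D$ by rounding up along all divisors that are exceptional over $X$ or over $X''$. It is big and its push-forward to $X''$ is $D''$. By (\ref{eq_defect}), its coefficient along a divisor $E$ exceptional over $X''$ is an integer not exceeding $\ord_E(D'')+C\cdot a_E(X'')$. Since $X''$ is $\QQ$-factorial, the components of $D''$ restrict to $\QQ$-Cartier divisors on $F$. Thus the restriction of these data to a general fiber contradicts Theorem~\ref{thm_gap}. This proves the claim.

The claim and (\ref{eq_prime}) give $S'\preceq C(1+t)M$. Consider the big divisor
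$$L=K_{X'}+t'D'=K_{X'}+t'G+t'M.$$
Its fractional part is supported on $S'$. In the decomposition
$$L=(\lfloor L\rfloor-S')+(\{L\}+S'),$$
the first summand is at least $L-2S'$, so it is pseudo-effective by the choice of $t'$. The nonzero coefficients of the second summand are at least $1$.

Since $t'G\leq\Omega/2$, the pair $(X',t'G)$ is $\epsilon$-log canonical. As $M$ is nef and big, there is an effective $\Xi\sim_{\RR}t'M$ such that $(X',t'G+\Xi)$ is $\frac\epsilon2$-log canonical. A $\QQ$-factorial minimal model of this pair is an $\frac\epsilon2$-log canonical variety, and on it the push-forward of $L$ satisfies the hypotheses of Theorem~\ref{thm_Birkar}. Hence $|\lfloor m_0L\rfloor|$ is birational, with $m_0$ depending only on $n$ and $\epsilon$.

Pushing forward to $X$, we see that $|L_0|$ is birational, where $L_0=\lfloor m_0(K_X+t'D)\rfloor$. We have
$$L_0\preceq m_0(1+t')D\quad\text{and}\quad\big(k-C(1+t)-1\big)D\preceq\lfloor kD\rfloor-K_X.$$
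If $k>(2n+1)m_0(1+t')+C(1+t)+1$, then $\lfloor kD\rfloor-K_X-(2n+1)L_0$ is big. By Proposition~\ref{prop_HMX}, the divisor $\lfloor kD\rfloor-K_X$ is potentially birational and $|\lfloor kD\rfloor|$ is birational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_adjoint}]
After a small modification we may assume that $X$ is $\QQ$-factorial. Since $D$ is big, for small $\delta>0$ we have $(1+\delta)D\sim_{\RR}K_X+\Delta'$, with $(X,\Delta')$ klt and $\Delta'$ big. Hence some $D$-MMP ends with a $\QQ$-factorial klt variety $X_1$ on which the push-forward $D_1$ is nef and big. Let $\Delta_1$ be the push-forward of $\Delta$.

Given a divisor $E$ over $X_1$, choose a common resolution $\pi\colon Y\to X$, $\psi\colon Y\to X_1$ on which it appears. Put $M=\pi^*(D-K_X-\Delta)$. Since $D_1=K_{X_1}+\Delta_1+\psi_*M$, we have
\begin{align*}
0&\leq\ord_E(D)-\ord_E(D_1)\\
&=a_E(X_1)-a_E(X,\Delta)-\ord_E(\Delta_1)-\ord_E(\psi^*\psi_*M-M)\leq a_E(X_1),
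\end{align*}
where the last inequality uses the negativity lemma. As $\ord_E(pD)$ is an integer, the integral divisor $pD_1$ satisfies condition iii) of Theorem~\ref{thm_main} on $(X_1,0)$, with $C=p$. Also $K_{X_1}\preceq D_1\preceq pD_1$. The theorem therefore applies, and $kpD$ and $kpD_1$ have the same sections.
\end{proof}

\section{Connection with minimal log discrepancies}

We use the standard description of log discrepancies on a cone. Let $X$ be the cone given by $(F,L)$, let $(X,B_X)$ be as in Corollary~\ref{cor_cone}, and put $a=a_{E_0}(X,B_X)$. For a prime divisor $Q$ on $F$, write $\{\ord_Q(L)\}=p_Q/e_Q$ in lowest terms. Let $b_Q$ be the coefficient in $B_X$ of the invariant divisor over $Q$, and put
$$B=\sum_Q\Big(1-\frac{1-b_Q}{e_Q}\Big)Q.$$
Then $(F,B)$ is klt and $-(K_F+B)\sim_{\RR}aL$. Given a divisor $E$ over $F$, consider the invariant valuation whose value on $f\in H^0(F,\cO_F(\lfloor kL\rfloor))$ is $\ord_E(f)+k(\lfloor\ord_E(L)\rfloor+1)$. It corresponds to a divisor over $X$, different from $E_0$, with center $x$ and log discrepancy
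\begin{equation}\label{eq_cone}
a_E(F,B)+a\big(1-\{\ord_E(L)\}\big).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor_cone}]
By assumption $a<q$, and the number (\ref{eq_cone}) is at least $q$. Hence
$$c_E:=a_E(F,B)-q\{\ord_E(L)\}$$
satisfies $0\leq c_E\leq a_E(F,B)$. Let $r$ be the denominator of $q$ and consider the ample divisor
$$D=r(K_F+B+qL)\sim_{\RR}r(q-a)L.$$
For every $E$ we have $\ord_E(D)\equiv-rc_E$ modulo $\ZZ$. Thus condition iii) of Theorem~\ref{thm_main} holds on $(F,B)$ with $C=r$. Condition i) is clear.

For a prime divisor $Q$ on $F$ we have $c_Q=(1-b_Q-qp_Q)/e_Q\geq0$. In particular $p_Q\leq1/q$, so the $c_Q$ lie in an ACC subset of $[0,1]$ depending only on $I$ and $q$. Therefore the coefficients of $\{D\}$ lie in a fixed DCC set. Moreover, $\{D\}$ is supported on $B$, whose nonzero coefficients are bounded away from $0$. After increasing $C$, condition ii) holds too.

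It follows that $|\lfloor mD\rfloor|$ is birational for some $m$ depending only on $n$, $q$, and $I$. Applying Proposition~\ref{prop_HMX} ii) on a resolution of $F$, we see that $K_F+(2n-1)mD$ is big. Adding $B$ gives $(2n-1)mr(q-a)>a$, that is,
$$q-a>\frac{q}{(2n-1)mr+1}.\qedhere$$
\end{proof}

\end{document}
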